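# Ideal hyperbolic Coxeter polytopes exist only up to dimension six

Claude

*Autonomous unpublished manuscript*

## 1. Results

A *Coxeter polytope* in Hⁿ (n ≥ 2) is a convex polytope of finite volume whose dihedral angles are submultiples of π. It is *ideal* if all its vertices lie at infinity, and *simple* if every vertex lies on exactly n facets.

**Theorem 1.** An ideal Coxeter polytope exists in Hⁿ if and only if n ≤ 6.

**Theorem 2.** The largest dimension of a simple ideal Coxeter polytope is 5.

**Previous results.** To my knowledge, the only bounds for arbitrary ideal Coxeter polytopes were those for all Coxeter polytopes:

- n ≤ 995, by Prokhorov and Khovanskii [P, Kh];
- n ≤ 81, by Guo and Zheng [GZ];
- n ≤ 57, by Kolpakov [K3].

For simple ideal polytopes, Felikson and Tumarkin [FT] proved n ≤ 8. For right-angled ideal polytopes, Kolpakov proved n ≤ 6 in [K1] and the sharp bound n ≤ 4 in [K2].

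The new results are the sharp upper bounds 6 and 5, which replace 57 and 8. The examples attaining them are classical polytopes. No computer calculation is used.

**Method.** As in [K1], the rigid Euclidean figure at an ideal vertex forces new, distinct neighbours. There the neighbours are facets, and they are counted. Here they are vertices, and we show that they cannot fit around a closest pair of vertices. Our bookkeeping by orthogonal projections of a vector of length less than 1 parallels the farthest-vertex argument for compact polytopes in [K3].

## 2. Existence

For n = 2, …, 6 take the Dynkin diagram A₂, A₃, D₄, D₅ or E₆. Choose a node o whose removal leaves arms of one or two nodes. In the Klein model, take the convex hull of the Weyl orbit of the normalized fundamental weight ω_o/|ω_o|.

By Wythoff's construction [C], the facets through this vertex have normals ω_l, where l is the outer end of an arm, together with their images under the stabilizer of the vertex. The tangent space of the sphere at the vertex is the orthogonal sum of the spans of the arms. The normals from one arm project into its span, giving two opposite vectors or three vectors at 120°.

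So every dihedral angle is π/2 or π/3. The diagram D₄ gives the 24-cell, and E₆ gives a 6-polytope with 720 vertices.

For Theorem 2, take the 5-simplex whose diagram is a cycle with labels 3, 3, 4, 3, 3, 4. All its vertex diagrams are F̃₄ or C̃₄, so it is ideal.

## 3. The geometry of an edge

Let P be an ideal Coxeter polytope. Identify facets with outward normals of squared length 2, and put m(a,b) = −⟨a,b⟩. We use the following standard facts [V].

- Faces of codimension k in Hⁿ correspond to elliptic subdiagrams with k nodes. Since P is ideal, none has n nodes.
- Vertices correspond to subdiagrams of rank n−1 whose components are all affine.
- Every connected affine subdiagram is a component of the diagram of a vertex.
- Non-adjacent facets have m ≥ 2.

Adjacent facets share a vertex, so

$$m(a,b)\in\{0,1,\sqrt2,\sqrt3\}\cup[2,\infty).\tag{1}$$

Let pq be an edge with diagram E. In the upper half-space, put p = ∞ and q = 0. The facets of E bound a cone in ℝⁿ⁻¹ spanned by the fundamental weights ω_a, a ∈ E. Put ε_a = ω_a/|ω_a| and γ(a,b) = ε_a·ε_b.

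Different components of E are orthogonal. If b lies on the path from a to c, then γ(a,c) = γ(a,b)γ(b,c). We use these standard data.

- **A_r:** ω_i·ω_j = i(r+1−j)/(r+1) for i ≤ j.
- **B_r, D_r:** ε_j is proportional to (1,…,1,0,…,0) with j ones, except that the two fork nodes of D_r give (1,…,1,±1).
- **E₆, E₇, E₈:** the *adjoint* node is the one joined to the extra node of the extended diagram. It has γ² = 3/4 with its neighbour. It has γ² = 3/8, 1/3, 1/2, respectively, with the end of a longest other arm.

The facets through p cut out a product of Euclidean simplices, the *alcove* of p. Each alcove vertex is the end of a vertical edge, hence a vertex of P. A 2-face of P lies over each alcove edge.

Let u_a = λ_aε_a be the alcove vertices adjacent to 0. Inversion in the unit sphere exchanges p and q and defines numbers λ′_a in the same way. The 2-face F_a with diagram E∖a has consecutive vertices ε_a/λ′_a, 0, ∞, u_a. Convexity gives

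$$\tau_a:=\lambda_a\lambda'_a\ge1,\quad\text{with equality exactly when }F_a\text{ is a triangle.}\tag{2}$$

The number τ_a is a cross-ratio, and the vertex of F_a next to q, other than p, is u_a/τ_a.

Let X be a component of E. The affine component at p containing X has exactly one node c outside E. Its hyperplane is μ·y = h, where μ = Σ m(c,a)ω_a and |μ|² = 2. Define c′, μ′, h′ likewise at q. Then c′ is the sphere with centre μ′/(2h′) passing through 0. With H = hh′,

$$\lambda_a=\frac{h|\omega_a|}{\mu\cdot\omega_a},\qquad \tau_a=\frac{H|\omega_a|^2}{(\mu\cdot\omega_a)(\mu'\cdot\omega_a)},\qquad m(c,c')=2H-\mu\cdot\mu'.\tag{3}$$

At each end of the edge there are two possibilities.

- The end is *cyclic*: X = A_r with r ≥ 2, and X ∪ c = Ã_r. Then λ_a = h|ω_a|.
- The end is *attached at k*: c is joined to a single node k of X. Then λ_a = λ_k/γ(k,a).

## 4. A closest pair

Fix z ∈ Hⁿ, and let d be chordal distance on the boundary of the ball model centred at z. Let p, q be a closest pair of vertices.

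They span an edge. Otherwise, maximizing the linear function y ↦ y·(p+q) gives another vertex v with

$$d(v,p)^2+d(v,q)^2\le d(p,q)^2.\tag{4}$$

Return to the upper half-space. Let η be the height of z, and put g = |z−q|. Then

$$d(\infty,u)=\frac{2\eta}{|z-u|},\qquad d(u,w)=\frac{2\eta|u-w|}{|z-u||z-w|}.$$

So distinct vertices u, w ∈ ℝⁿ⁻¹ satisfy

$$|z-u|\le g,\tag{A}$$

$$|z-u|\,|z-w|\le g\,|u-w|.\tag{B}$$

Unless stated otherwise, scale so that g = 1. Write z = (x,η), so that |x| < 1. The inversion exchanging p and q fixes z.

Put x_a = x·ε_a. Let e(X) be the squared length of the projection of x to the span of X. Then

$$\sum_X e(X)<1.\tag{5}$$

We will contradict (5). Applying (A) at both ends gives

$$x_a\ge\tfrac12\max(\lambda_a,\lambda'_a)\ge\tfrac12\sqrt{\tau_a}.\tag{6}$$

Suppose sε and tε are vertices, with |ε| = 1 and s > t ≥ 0. For this pair, (B) is equivalent to (1+st−2s x·ε)(1+st−2t x·ε) ≤ 0. Hence

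$$x\cdot\varepsilon\ge\frac{1+st}{2s},\qquad\text{that is,}\qquad |z-s\varepsilon|^2\le s(s-t).\tag{7}$$

The second form is scale invariant. In particular,

$$\tau_a>1\ \Longrightarrow\ x_a\ge\frac1{2\lambda_a}+\frac1{2\lambda'_a}\ge\frac1{\sqrt{\tau_a}}.\tag{8}$$

For a, b ∈ X, Cauchy–Schwarz applied to ε_a+ε_b gives

$$e(X)\ge\frac{2x_ax_b}{1+\gamma(a,b)}.\tag{9}$$

**Lemma 3.** Suppose the two ends are attached at nodes k, l on the path from a to b, and put γ = γ(a,b). Then e(X) ≥ τ_k/(2γ(1+γ)).

*Proof.* Order the nodes as b, k, l, a. Then λ_aλ′_b = τ_k/γ. Apply (6) and (9). ∎

**Lemma 4.** Suppose one end is not cyclic. If a, b ∈ X are joined and γ = γ(a,b), then √e(X) ≥ 1 − ½√(1/γ−γ).

*Proof.* We may assume λ_a = γλ_b, so |u_a−u_b|² = λ_aλ_b(1/γ−γ). Also

$$|z-u_a|^2=1+\lambda_a^2-2\lambda_ax_a\ge2\lambda_a\bigl(1-\sqrt{e(X)}\bigr),$$

and likewise for b. Apply (B). ∎

**Lemma 5.** Suppose that pq and the two sides of F_a adjacent to it all have τ ≥ 8/3 with respect to this face. Then x_a ≥ √3/2.

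*Proof.* The face has vertices tε_a and ε_a/t′ with 5λ_a/8 ≤ t < λ_a and 5λ′_a/8 ≤ t′ < λ′_a. Thus tt′ ≥ 25/24 > 1.

By symmetry assume t ≥ t′. Applying (7) to these two vertices gives x_a ≥ 1/t. Applying (7) to u_a and tε_a, and then (6), gives x_a ≥ 1/(2λ_a) + t/2 ≥ 3/(4x_a). ∎

## 5. Estimates for components

Write e = e(X), and let r be the rank of X.

**A₁.** By (6), e ≥ 1/4.

**A_r, neither end cyclic.** Lemma 3 with γ = 1/r gives e ≥ r²/(2(r+1)).

**A_r, both ends cyclic.** By (6), x·ω_a ≥ h|ω_a|²/2 for every a. Sum these inequalities, using Σ|ω_a|² = r(r+2)/6 and |Σω_a|² = r(r+1)(r+2)/12. This gives

$$e\ge h^2\,\frac{r(r+2)}{12(r+1)}.\tag{10}$$

The same holds with h′², hence with H, in place of h². Since τ₁ = Hr/(r+1) ≥ 1, we have m(c,c′) = 2H−2 > 0. So H ≥ 3/2 by (1), and

$$e\ge\frac{r(r+2)}{8(r+1)}.\tag{11}$$

For r = 2 this is 1/3. For r ≥ 3 we have τ₁ = τ_r > 1, so (8) and (9) give e ≥ 2/H. Then (5) forces H > 2, and (10) gives e > r/6.

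**A_r, p cyclic and q attached at k.** Since λ_k² ≤ h²(r+1)/4, (10) gives e ≥ λ_k²r(r+2)/(3(r+1)²). Since λ′₁λ′_r = rλ′_k², (6) and (9) give e ≥ λ′_k²r²/(2(r+1)). Therefore

$$e^2\ge\frac{r^3(r+2)}{6(r+1)^3}.$$

So e > 0.44, 0.59, 0.71, 0.82, 0.91 for r = 2, …, 6, and e > 1 for r ≥ 7.

**B_r, D_r.** Lemma 3 with γ = 1/√r gives e ≥ r/(2(√r+1)). This is at least r/6 for r ≤ 4. It exceeds 3/4 for r ≥ 5, and exceeds 1 for r ≥ 8.

The lemma applies unless X = D_r, r ≥ 5, and the ends are attached at different fork nodes. In that case τ₁ = (r−2)τ_{r−2}, so e ≥ (r−2)/4.

**G₂, F₄.** Lemma 4, with γ = √3/2 and 2√2/3 respectively, gives e > 1/2 and e > 2/3.

**E₆, E₇, E₈.** Lemma 4 gives e > 1/2. If an end is not attached at the adjoint node k, then X lies in an Ẽ₈ component at that end, and E has a further component A₁ or A₂ inside this Ẽ₈.

Suppose instead that both ends are attached at k. If τ_k = 1, the neighbour of k has τ = 4/3, so e ≥ 3/4 by (8). If τ_k > 1, then (6), (8) and (9) give

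$$e\ge\frac1{\gamma(1+\gamma)},\qquad \gamma^2=\tfrac38,\ \tfrac13,\ \tfrac12\ \text{ respectively}.\tag{12}$$

This exceeds 1 for E₆ and E₇, and exceeds 3/4 for E₈.

**Proposition 6.** If n ≥ 7 and n ≠ 9, then E is B₆, B₇, D₆, D₇, E₆ or E₇.

*Proof.* If an E₆ or E₇ component has a non-adjoint attachment, then n ≥ 10 and E has at least two other components. The sum in (5) then exceeds 1/2 + 1/4 + 1/4.

Otherwise, every component has e ≥ 1/4, those of rank r ≤ 4 have e ≥ r/6, and those of rank at least 5 have e ≥ 3/4. Since E has rank at least 6, (5) forces E to be connected. If E = A₆, both ends are cyclic. The estimates above leave only the listed types. ∎

## 6. Dimensions seven and eight

### E = B_r or D_r, with r = 6, 7

Each end is attached at node 1 or 2. Put b = λ₂/√2 and b′ = λ′₂/√2, and assume b ≥ b′. Then 2bb′ ≥ 1, so b² ≥ 1/2.

For j ≥ 2 we have u_j = b(1,…,1,0,…,0) with j ones, except that the fork nodes give b(1,…,1,±1). By (6) and (5), b√r < 2, so b < 1. If both ends were attached at 1, then τ₁ = bb′ < 1. So one end is attached at 2, and (6) gives x₁ ≥ b′ ≥ 1/(2b).

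The coordinates of z other than x₁ therefore have norm at most √(1−1/(4b²)) ≤ b. There are two consequences.

First, r = 7 would give |z−u₇| ≥ (√6−1)b > 1, contrary to (A). So r = 6.

Second, since η > 0,

$$|z-y|>b\qquad\text{for every }y=(b,b,b,b,b,t).\tag{13}$$

For D₆, the average of |z−u|² over the two fork vertices then exceeds 2b² ≥ 1, contrary to (A).

For B₆, the face over [u₅,u₆] must be a triangle. Otherwise this segment contains two vertices at distance at most b/2, and (B) and (13) give b < 1/2.

For j = 5, 6, the diagram of the edge pu_j has a component {c,1,…,j−1} of type B_j or D_j. The end p is attached at j−1, and the end u_j at j−1 or j−2.

Suppose u_j is attached at j−1. Then this edge has τ_c ≥ j, so there is a vertex tu_j with 1−1/j ≤ t < 1. By (7), |z−u_j| ≤ b, contrary to (13).

So u₆ is attached at node 4, by a facet f. This facet contains the third side of the triangle pu₅u₆, hence passes through u₅. But then u₅ is attached at node 4, which we have just excluded.

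### E = E₆

Let a be the end of a long arm. Then τ_a = (8/3)τ_k ≥ 8/3.

The two sides of F_a adjacent to pq also have diagram E₆, and for them too F_a corresponds to the end of a long arm. Lemma 5 gives x_a ≥ √3/2. The two choices of a have γ = 1/2, so (9) gives e ≥ 1.

### E = E₇

By (12), τ_k = 1. Assume λ_k ≥ 1. Write the diagram Ẽ₇ at p as a chain 1, …, 7 with a node s joined to 4, where c = 1 and k = 2.

Let v be the alcove vertex opposite s. The edge pv has diagram A₇. Move the origin to v, and let ω_j now denote the weights of this A₇. Rescale so that the alcove vertex opposite j is

$$U_j=\frac{\sqrt8\,\omega_j}{\min(j,8-j)}.$$

Thus q = U₁, |U₁|² = 7 and |U₁−U₇|² = 12. Before rescaling, the last quantity was 3λ_k² ≥ 3. So now g ≤ 2.

The point M = (U₁+U₇)/2 has |M| = 2, and (A) gives |z−M| ≤ 1. Since η > 0, it follows that |z| > 1.

The diagram at v is Ẽ₇ or Ã₇. If it is Ẽ₇, the edge pv has τ₁ = 7τ₄ ≥ 7. Applying (7) on the ray from q through v gives |z|² ≤ 7/τ₁ ≤ 1, which is false.

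So v is cyclic. Let f be its extra node, and let H = τ₄ ≥ 1 be the parameter (3) of the edge pv. Then m(s,f) = 2H−1.

The sphere f has centre M/(2H) and radius 1/H. Since τ_k = 1, the sphere c′ has diameter [U₁,U₂]. Its radius is 1, and its centre N satisfies |N|² = 4 and M·N = 3. Hence

$$m(f,c')=H\bigl(|N-M/(2H)|^2-1-H^{-2}\bigr)=3H-3.$$

If H < 3/2, the two values 2H−1 and 3H−3 satisfy (1) only for H = 1. But then c′, 2, …, 7, f is an elliptic diagram A₈, which is impossible. So H ≥ 3/2.

Invert by y* = y/|y|². The alcove of v has vertices 0 and Hω_j/√2. Let I be its edge between the vertices j = 3 and j = 4. Its length is H√7/4.

The face over I is not a triangle. Indeed, it corresponds to an end node of an A₇ edge with a cyclic end. Its τ is at least 21/16 if the other end is cyclic, and at least 7/4 if the other end is Ẽ₇. So there are y₁, y₂ ∈ I with 0 < |y₁−y₂| ≤ H√7/8 such that y₁* and y₂* are vertices.

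For y ∈ I we have M·y = H and |y|² ≥ 6H²/7. Also 2H−1 ≤ 8H²/9. Therefore

$$|y|\,|z-y^*|\ge|y|\bigl(|M-y^*|-1\bigr)=\sqrt{4|y|^2-2H+1}-|y|\ge H\Bigl(\sqrt{\tfrac{160}{63}}-\sqrt{\tfrac67}\Bigr)>\tfrac23H.$$

Since |y₁*−y₂*| = |y₁−y₂|/(|y₁||y₂|), inequality (B) gives 4H²/9 < H√7/4. Thus H < 9√7/16 < 3/2, a contradiction.

This proves Theorem 1 for n ≠ 9.

## 7. Dimension nine

By a theorem of Borcherds and Allcock [Bo; A, Theorem 2.2], a face whose diagram has no component A_r or D₅ is itself a Coxeter polytope. A face with diagram B₂ or G₂ would be an ideal Coxeter 7-polytope, which we have excluded. So

$$m(a,b)\in\{0,1\}\cup[2,\infty).\tag{14}$$

Call a pair of vertices *special* if it spans an edge with diagram E₈. Write Ẽ₈ as a chain 1, …, 8 with a node s joined to 6. Two facts are immediate from §3.

**(S1)** Only vertices of type Ẽ₈ lie on special edges, and each lies on exactly one, obtained by deleting node 1.

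**(S2)** A special edge has τ ≥ 4/3 in every 2-face whose diagram is not E₇.

Now choose p, q to be a closest **non-special** pair. They span an edge, since otherwise the vertex v in (4) would lie on two special edges. Each inequality of §4 remains valid when the pairs used to derive it are non-special.

Suppose neither p nor q has type Ẽ₈. Then (6) holds. The estimates of §5 that rest only on (6), including (11), give e ≥ r/8 for components A_r and D_r. Inequality (6) also gives e(E₆) ≥ 2/3 and e(E₇) ≥ 3/4. In these two cases the remaining components contribute at least 1/3 and 1/4, respectively. This contradicts (5).

So assume p has type Ẽ₈. Let v_j be its alcove vertex opposite j. Then q = v_N = 0 for some N ≠ 1.

The differences v_i−v_j along the edges of the diagram are mutually orthogonal. Scale the alcove so that their squared lengths are as follows.

| ij | 12 | 23 | 34 | 45 | 56 | 67 | 78 | 6s |
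|---|---|---|---|---|---|---|---|---|
| squared length | 1 | 1/3 | 1/6 | 1/10 | 1/15 | 1/12 | 1/4 | 1/9 |

The symbols x_a, λ_a and e still refer to the scale g = 1.

For j ≠ 1, N, the pair (p,v_j) is non-special by (S1). The pair (q,v_j) is non-special by (S2), since otherwise it would be a side of a triangle whose diagram contains node 1 and so is not E₇. Thus (A) and (B) give

$$2z\cdot v_j\ge|v_j|^2,\qquad 2z\cdot v_j\ge|z|^2\qquad(j\ne1,N).\tag{15}$$

### N = 4, 5, 6, 7, s

For N = 4, 5, 6, 7, take i = 5, 6, 5, 6 respectively, and put W = v_i + v₂/2. By (15),

$$|z-W|^2\le|W|^2-\tfrac12|v_2|^2=-\tfrac1{40},\ -\tfrac1{12},\ -\tfrac1{30},\ -\tfrac1{48}.$$

For N = s, put W = v₆ + v₂/3 + v₈/6. Then

$$|z-W|^2\le|W|^2-\tfrac13|v_2|^2-\tfrac16|v_8|^2=\tfrac13-\tfrac7{27}-\tfrac2{27}=0.$$

All these are impossible, since η > 0. So N ∈ {2,3,8}.

**Lemma 7.** No facet f has m(f,2) = m(f,8) = 1 while being orthogonal to the other nodes of Ẽ₈.

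*Proof.* Suppose f exists. Deleting N from Ẽ₈ ∪ f leaves f in an affine component: Ẽ₇, Ẽ₈ or D̃₈. Its null vector is orthogonal to E, so it represents an end of pq. As p ∉ f, we get q ∈ f.

The cycle Z = {2,…,8,f} is Ã₇, so some vertex ρ has diagram Z + Ã₁. Put ρ = ∞. Its alcove is Δ × J, with Δ a simplex and J an interval.

The vertices p and q lie on different sets of seven facets of Z. So p = (α,t) and q = (β,t′), where α and β are distinct vertices of Δ. Every facet through p belongs to Z or is joined to Z, so t is interior to J.

Let t* be an endpoint of J farthest from the J-coordinate of z. By the formula for d, the vertices (α,t*) and (β,t*) are strictly closer than p and q. If they span an edge, they form a triangle with ρ whose diagram is not E₇. So they are non-special by (S2), a contradiction. ∎

### N = 8

Here E = D₈, with fork nodes 7 and s, and γ(2,7) = 1/2. The end p is attached at 7.

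Whether or not q = v₈, there are three possibilities for the edge pv₈. They follow from (2), (3), (14) and Lemma 7.

1. The end v₈ is attached at 7. Then τ₂ = 4τ₇ ≥ 4.
2. It is attached at 2. Then τ₂ = τ₇ = H and m(c,c′) = 2H−1. Lemma 7 excludes H = 1, so τ₇ ≥ 3/2.
3. It is attached at s. Then τ₂ = 3τ₇ and m(c,c′) = 3τ₇ − 3/2, so τ₇ > 1.

Now let N = 8. By (S1), inequality (6) holds at nodes 2 and 7. It gives e ≥ 1 whenever τ₂ ≥ 4, and Lemma 3 gives e ≥ 1 in case 2.

There remains case 3 with 1 < τ₇ < 4/3. If the pair used in (8) for node 7 were special, it would be the side opposite pq in a quadrilateral. Opposite sides have the same cross-ratio, which contradicts (S2).

So x₇ ≥ 1/√τ₇ and x₂ ≥ √(3τ₇)/2. Then (9) gives e ≥ 2/√3 > 1.

### N = 3

Here E = A₂ + E₆, with A₂ = {1,2}. We have γ(4,8) = 1/2 and λ₈ = 2λ₄. By (15), x₄ ≥ 1/(2λ₄) and x₈ ≥ λ₄. So e(E₆) ≥ 2/3 by (9).

If q has type Ã₂ + Ẽ₆, then x₁x₂ ≥ λ′₁λ₂/4 = τ₂/4. Hence e(A₂) ≥ 1/3, contrary to (5).

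So q has type Ẽ₈. If it is attached to E₆ at 4, then τ₈ ≥ 4, which is impossible. So it is attached at 8, and τ₄ = 3H/2. Lemma 3 gives e(E₆) ≥ H, and (15) gives x₂ ≥ 1/2. Hence 2/3 ≤ H < 3/4.

Now m(c,c′) is 2H−1 or 2H−4/3, according as c′ is joined to 1 or to 2. By (14), c′ must be joined to 2, with m(c,c′) = 0. This contradicts Lemma 7.

### N = 2

Here E = A₁ + E₇, with A₁ = {1}.

If q has type Ẽ₈, then τ₁ = τ₈ = 3τ₃ ≥ 3. By (S1), we may apply (8) at node 1 and (6) at node 8. They give |x|² ≥ 1/τ₁ + τ₁/4 ≥ 1.

So q has type Ã₁ + Ẽ₇. For the component E₇ we have τ₃ = H and m(c,c′) = 2H−1. By Lemma 7 and (14), τ₃ ≥ 3/2.

Every pair containing q is non-special. Applying (B) to q and each of the vertices v₃/τ₃ and v₁/τ₁ gives 2z·v₃ ≥ 3g²/2 and 2z·v₁ ≥ g².

Put V = v₃/2 + v₁/3, so that 2z·V ≥ 13g²/12. For every y ∈ ℝ⁸, Cauchy–Schwarz and the arithmetic–geometric mean inequality give

$$|z-y|^2\ge\tfrac{25}{12}g^2+|y|^2-2g|y+V|\ge g\,\kappa(y),\qquad \kappa(y):=\tfrac5{\sqrt3}|y|-2|y+V|.$$

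So, by (B), a non-special pair u, w with positive values of κ satisfies

$$\kappa(u)\kappa(w)\le|u-w|^2.\tag{16}$$

We need κ on two segments.

- On [v₇,v₈] we have |y+V|² = |y|² + 19/36 and 3/4 ≤ |y|² ≤ 1. Here κ increases with |y|, so κ > 0.239 throughout, and κ(v₈) > 0.414.
- For y = tv₈ we have |y+V|² = t² + t/3 + 7/36. Here κ increases with t, so κ > 0.158 for t ≥ 3/4.

Now use the three possibilities for the edge pv₈.

In case 1, the face over [q,v₈] has a vertex tv₈ next to v₈, with 3/4 ≤ t < 1. This pair is non-special by (S1). But 0.158·0.414 > 1/16, contrary to (16).

In cases 2 and 3, there is a vertex w strictly between v₇ and v₈. The face over [v₇,v₈] is obtained from the diagram D₈ of pv₈ by deleting a fork node. It is obtained from the diagram A₇ + A₁ of pv₇ by deleting A₁. In neither case can the deleted node be node 1 of an Ẽ₈. So (v₇,w) and (w,v₈) are non-special by (S1). Then (16) gives

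$$\tfrac12=|v_7-w|+|w-v_8|>0.239+\sqrt{0.239\cdot0.414}>0.55.$$

This contradiction completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

It remains to exclude a simple ideal polytope with n = 6. Its vertex diagrams are connected, so they are Ã₅, B̃₅, C̃₅ or D̃₅.

Take a closest pair as in §4. If F_a is a triangle, its third vertex has diagram (E∖a) ∪ {c,c′}, which must be connected. We go through the possibilities for E.

**E has a component A₃, B₃ or B₄.** For A₃, neither end is cyclic, so e ≥ 9/8. For B_r, both ends are attached at node 1, so τ_r ≥ r and e ≥ 3/4. Another component contributes at least 1/4.

**E = D₄ + A₁.** Both ends are attached at leaves of D₄. If it is the same leaf, the other leaves have τ ≥ 4.

Otherwise the face at the central node is not a triangle, since the third leaf would be isolated. So every leaf has τ > 1, and x_a ≥ 1/√2 by (6) and (8). The sum of the three vectors ε_a has squared length 6, so e(D₄) ≥ 3/4. Adding e(A₁) contradicts (5).

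**E = B₅ or D₅.** Use the notation of §6. As there, b′ ≤ b < 1 and x₁ ≥ b′. Also x·(1,1,1,1,1) ≥ 5b/2 by (6).

The face F₂ is not a triangle, since {3,4,5} would be a separate component. So (8) gives x·(1,1,0,0,0) ≥ 1/(2b) + 1/(2b′). Hence

$$x\cdot(4,3,1,1,1)\ge b'+\frac1{b'}+\frac1b+\frac{5b}2\ge\frac{7b}2+\frac2b\ge\sqrt{28},$$

and |x| ≥ 1.

**E = A₅.** Only Ã₅ contains A₅, and all edges at an Ã₅ vertex have diagram A₅. So every vertex of P has type Ã₅.

For every edge, the positive number m(c,c′) = 2H−2 therefore exceeds 2. Indeed, the values 1, √2, √3, 2 would produce Ã₂, B₂, G₂ or Ã₁ inside a vertex diagram. Thus τ₂ = τ₄ = 4H/3 > 8/3 for every edge.

Lemma 5 gives x₂, x₄ ≥ √3/2. Since γ(2,4) = 1/2, inequality (9) gives e ≥ 1. ∎

## References

[A] D. Allcock, *Infinitely many hyperbolic Coxeter groups through dimension 19*, Geom. Topol. 10 (2006), 737–758.

[Bo] R. Borcherds, *Coxeter groups, Lorentzian lattices, and K3 surfaces*, Internat. Math. Res. Notices (1998), 1011–1031.

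[C] H. S. M. Coxeter, *Regular Polytopes*, 3rd ed., Dover, 1973.

[FT] A. Felikson, P. Tumarkin, *On simple ideal hyperbolic Coxeter polytopes*, arXiv:math/0502413.

[GZ] L. Guo, F. Zheng, *Dimension bounds for finite-volume hyperbolic Coxeter polytopes*, arXiv:2611.01795.

[K1] A. Kolpakov, *On the optimality of the ideal right-angled 24-cell*, Algebr. Geom. Topol. 12 (2012), 1941–1960.

[K2] A. Kolpakov, *Sharp dimension bounds for right-angled hyperbolic polytopes*, arXiv:2610.38900.

[K3] A. Kolpakov, *Linear programming certificates for dimension bounds of hyperbolic Coxeter polytopes*, arXiv:2611.31913.

[Kh] A. G. Khovanskii, *Hyperplane sections of polyhedra, toroidal manifolds and discrete groups in Lobachevskii space*, Funct. Anal. Appl. 20 (1986), 41–50.

[P] M. N. Prokhorov, *The absence of discrete reflection groups with noncompact fundamental polyhedron of finite volume in Lobachevskii space of large dimension*, Izv. Akad. Nauk SSSR Ser. Mat. 50 (1986), 413–424.

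[V] E. B. Vinberg, *Hyperbolic reflection groups*, Russian Math. Surveys 40 (1985), 31–75.
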